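\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathsf{e}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{\textbf{Nonlinear Scattering Theory for the\\ Einstein-Maxwell-Klein-Gordon System\\ near De Sitter-Reissner-Nordstr\"om Black Holes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the wave operators and prove asymptotic completeness for a self-gravitating charged scalar field near a De Sitter-Reissner-Nordstr\"om black hole, in spherical symmetry. The data are posed on the horizons and need only decay polynomially. We then show that generic data produce weak null singularities on the horizons. This also holds for a neutral massless field with zero cosmological constant, which proves the spherically symmetric analogue of a conjecture of Dafermos, Holzegel and Rodnianski.
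\end{abstract}

\section{Introduction}

A scattering theory attaches to each solution of a field equation the radiation that it emits, and shows that this radiation can be prescribed freely and determines the solution. Outside a black hole the radiation is recorded on the horizons, so one has to solve a Goursat problem. For linear fields this is well understood, even when superradiance destroys the positivity of the energy. We refer to Bachelot \cite{Ba04} for step-like electrostatic potentials, to Dafermos-Rodnianski-Shlapentokh-Rothman \cite{DRS18} for Kerr, and to Georgescu-G\'erard-H\"afner \cite{GGH17} and Millet \cite{Mi20} for De Sitter-Kerr. Besset \cite{Be19} proved asymptotic completeness and solved the Goursat problem for the charged Klein-Gordon equation on De Sitter-Reissner-Nordstr\"om spacetime, when the charge product is small. Linearized gravity is treated in \cite{Ma22}, and recent progress on large charges and fast rotation can be found in \cite{Ga26,Hi26a}.

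Much less is known when the field acts back on the geometry. Nonlinear stability theorems such as \cite{HV18,Hi18,Hi26b} show that the radiation decays, but do not say which radiation occurs. In the other direction, Dafermos-Holzegel-Rodnianski \cite{DHR} construct vacuum black holes from data on the event horizon and null infinity. Their data must decay exponentially, at a rate which is large compared with the surface gravity, because the red-shift becomes a blue-shift in backward time. Forward evolution does not produce such decay in general, so the two halves do not fit together. To our knowledge, no class of data was known on which the wave operators of a gravitating system near a black hole are both defined and invertible. For polynomially decaying data, it is conjectured in \cite{DHR} that a solution still exists, and that generically its Christoffel symbols fail to be square integrable at the event horizon. A linear counterpart was proved by Dafermos and Shlapentokh-Rothman \cite{DS17}.

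In the present work we couple the equation of \cite{Be19} to the Einstein and Maxwell equations, and we answer both questions in spherical symmetry. Three difficulties appear which have no linear analogue. The position of each horizon depends on the whole solution. The horizons are in general singular. Finally the mass and the charge change, so that the times and the phases of two nearby solutions drift apart.

We therefore do not evolve in time. We put free data on a complete timelike tube of constant radius and evolve \emph{sideways}, towards the horizons. In this direction the Raychaudhuri equations are always integrated in their stable sense, and the horizons are found automatically. The wave operators are then obtained by inverting the map from the tube to the horizons. The exchange of time and space in $1+1$ dimensions is classical, and our linear kernels are a form of the transformation operators of \cite{Mar86}. The blow-up mechanism is that of mass inflation \cite{PI90,Da05,LO19}. The use of the linear scattering operator to transfer tails goes back to \cite{DS17,LOS23}.

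Spherical symmetry is essential to the method, and the vacuum conjecture without symmetry is not settled here. We do not claim that the decay exponents below are optimal.

\paragraph{Plan of the paper.}
\begin{itemize}
\item \textbf{Section \ref{s2}: The equations in the exterior region.} We fix the gauge and describe the free data on the tube.
\item \textbf{Section \ref{s3}: Global geometry of the solutions.} We solve the sideways problem, then build the horizons and the scattering data.
\item \textbf{Section \ref{s4}: Analytic scattering theory.} We state and prove the scattering results.
\item \textbf{Section \ref{s5}: Geometric consequences.} We treat large data and the asymptotically flat case, and prove that the horizons are generically singular.
\end{itemize}

\paragraph{Statement of the main scattering results.}
The following statements are simplified; precise ones are given in Sections \ref{s4} and \ref{s5}. Fix a cosmological constant $\Lambda>0$, a subextremal black hole with parameters $(M^\circ,Q^\circ)$, and a field of charge $q$ and mass $m$. We consider two hypotheses on the spherically symmetric \emph{linear} equation:
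\[
\text{(H)\ \ there is no real resonance;}\qquad
\text{(H$^+$)\ \ there is no resonance in }\{\Im\omega\ge0\}.
\]
Both hold if $m>0$ and $|q|$ is small, which is the regime of \cite{Be19}. Hypothesis (H) does not exclude growing modes such as those of \cite{BH21}.

The future scattering data of a solution consist of its final parameters $(M_+,Q_+)$ and of a pair $f^+=(f_1,f_2)$. Here $f_j=rD_\tau\phi$ on the event horizon ($j=1$) and on the cosmological horizon ($j=2$), and $\tau\in\R$ is a multiple of the logarithm of the affine parameter. Past data $(M_-,Q_-,f^-)$ are defined in the same way. For $p\ge3$ put
\[
\|f\|:=\sup_\tau\,(1+|\tau|)^p\big(|f|+|f'|\big).
\]
The first result is the existence of the wave operators and of the scattering operator (Theorems \ref{wave} and \ref{smatrix}).

\begin{theorem}
Assume \textup{(H)}. For all $(M_-,Q_-)$ close to $(M^\circ,Q^\circ)$ and all $f^-$ with $\|f^-\|$ small, there is a unique small global solution with these past data. It has future data $(M_+,Q_+,f^+)$ with
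\[
\|f^+\|\simeq\|f^-\|,\qquad |M_+-M_-|+|Q_+-Q_-|\lesssim\|f^-\|^2 .
\]
The map from past to future data is injective, and it reaches all sufficiently small future data.
\end{theorem}

These solutions contain all small regular perturbations of the black hole (Theorem \ref{cauchy}).

\begin{theorem}
Assume \textup{(H$^+$)}. Take $C^2$-small initial data on two null segments which start from a common sphere and cross the horizons. Then the exterior part of their development is a region of one of the above solutions.
\end{theorem}

The last result requires no smallness (Theorem \ref{sing}).

\begin{theorem}
Assume either $\Lambda>0$ and \textup{(H)}, or $\Lambda=q=m=0$ and $|Q^\circ|<M^\circ$. Let $p>3$. Any future data with $\|f\|<\infty$ are attained by a solution near timelike infinity, whose metric extends continuously to the event horizon. For an open and dense set of data, the Ricci curvature is not integrable along any radial null geodesic which reaches this horizon. Moreover the Christoffel symbols are not square integrable in the coordinates of the extension.
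\end{theorem}

\paragraph{Notations and conventions.}
The signature is $(-,+,+,+)$. We write $\jp t=1+|t|$ and $t_+=\max(t,0)$. The notation $a\lesssim b$ means $a\le Cb$, and $a\simeq b$ means $a\lesssim b\lesssim a$. Subscripts $u,v$ on functions denote partial derivatives, and $\nabla=(\partial_u,\partial_v)$ when applied to functions of $(u,v)$. A superscript $\circ$ refers to the stationary background. \emph{A dot always denotes the difference between two solutions.} We put
\[
y:=|u-v|,\qquad\mu(t):=\jp t^{-5/4},\qquad \E:=\ee^{-cy},
\]
where $c>0$ may decrease from one occurrence to the next.

\section{The equations in the exterior region}\label{s2}

Subsection \ref{s21} gives the reduced equations. Subsection \ref{s22} introduces the tube and its data, and Subsection \ref{s23} the function spaces.

\subsection{The system in spherical symmetry}\label{s21}

Let $D=\dd-\ii qA$ and $\mathfrak F=\dd A$. The system is
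\begin{gather*}
\mathrm{Ric}-\tfrac12Rg+\Lambda g=2T,\qquad \nabla^a\mathfrak F_{ab}=-q\Im(\bar\phi D_b\phi),\qquad D^aD_a\phi=m^2\phi,\\
T_{ab}=\mathfrak F_{ac}\mathfrak F_b{}^c+\Re(D_a\phi\overline{D_b\phi})-g_{ab}\big(\tfrac14\mathfrak F_{cd}\mathfrak F^{cd}+\tfrac12D^c\phi\overline{D_c\phi}+\tfrac12m^2|\phi|^2\big).
\end{gather*}
In spherical symmetry we write
\[
g=-\Omega^2\dd u\,\dd v+r^2g_{\mathbb S^2},\qquad \sigma=\log\Omega^2,\qquad \mathfrak F=\frac{Q\Omega^2}{2r^2}\,\dd u\wedge\dd v .
\]
With $G:=1-Q^2r^{-2}-\Lambda r^2-m^2r^2|\phi|^2$, the equations become (compare \cite{Ko13})
\begin{gather}
(rr_u)_v=-\tfrac14\Omega^2G,\label{er}\\
\sigma_{uv}=\frac{2r_ur_v}{r^2}-2\Re(D_u\phi\overline{D_v\phi})+\frac{\Omega^2}{2r^2}\Big(1-\frac{2Q^2}{r^2}\Big),\label{es}\\
D_u(r^2D_v\phi)+D_v(r^2D_u\phi)=-\tfrac12m^2r^2\Omega^2\phi,\label{kg}\\
Q_u=-qr^2\Im(\bar\phi D_u\phi),\qquad Q_v=qr^2\Im(\bar\phi D_v\phi),\label{eq}\\
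(\Omega^{-2}r_u)_u=-r\Omega^{-2}|D_u\phi|^2,\qquad(\Omega^{-2}r_v)_v=-r\Omega^{-2}|D_v\phi|^2.\label{ray}
\end{gather}
Solutions have $\sigma,\phi,Q\in C^1$ and $r\in C^2$, and satisfy the equations in integrated form.

Let $F(r;M,Q)=1-2M/r+Q^2/r^2-\Lambda r^2/3$. Until Section \ref{s5} we assume that $\Lambda>0$ and that $F=F(\cdot\,;M^\circ,Q^\circ)$ is positive between two simple zeros $0<r_1<r_2$. We put $\kappa_j=|F'(r_j)|/2$ and fix $r_0\in\,]r_1,r_2[$. The \emph{background} is the solution on $\R^2$ with
\[
\phi=0,\qquad\Omega^2=F(r),\qquad r_v=-r_u=F(r)/2,\qquad r=r_0\text{ on }\{u=v\}.
\]
It satisfies $\Omega^2\simeq\ee^{-\kappa_1y}$ for $u\ge v$ and $\Omega^2\simeq\ee^{-\kappa_2y}$ for $v\ge u$. All constants below are locally uniform in $(M^\circ,Q^\circ)$.

Let $x=(v-u)/2$ and $\omega_j=qQ^\circ(r_0^{-1}-r_j^{-1})$. A number $\omega$ with $\Im\omega\ge0$ is a \emph{resonance} if the equation
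\begin{equation}\label{ode}
-r^{-2}\partial_x(r^2\partial_x\varphi)+m^2F\varphi=\big(\omega-qQ^\circ(r_0^{-1}-r^{-1})\big)^2\varphi
\end{equation}
has a nonzero solution which is asymptotic to a multiple of $\ee^{\ii(\omega-\omega_j)|x|}$ as $r\to r_j$, for $j=1,2$. Up to a real shift of $\omega$, this is the usual notion for the spherically symmetric mode.

\subsection{The tube and its data}\label{s22}

Let $I$ be an interval and $\Gamma=\{(t,t):t\in I\}$. An \emph{exterior solution} is a solution on $I\times I$ such that $A_u=0$ everywhere and
\[
r=r_0,\qquad r_v=-r_u=\Omega^2/2,\qquad A_v=0\qquad\text{on }\Gamma .
\]
This is only a choice of gauge near a timelike tube $\{r=r_0\}$. One parametrizes the tube so that its velocity has square $-g^{-1}(\dd r,\dd r)$, and labels each null cone by the time at which it meets the tube. The remaining freedom is a time translation and a constant phase, which we regard as part of the solution.

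Define $h$ by
\begin{equation}\label{eh}
h_{uv}=-\frac{qQ\Omega^2}{2r^2},\qquad h=\nabla h=0\ \text{ on }\Gamma,
\end{equation}
so that $D_u=\partial_u$ and $D_v=\partial_v+\ii h_v$. Put $\alpha=\ee^{\ii h}rD_u\phi$ and $\beta=rD_v\phi$. Then \eqref{kg} gives
\begin{equation}\label{sys}
\begin{aligned}
\phi_u&=\ee^{-\ii h}\alpha/r,\\
\alpha_v&=-\ee^{\ii h}\Big(\frac{r_u}{r}\beta+\frac{\Omega^2}{4}\Big(m^2r-\frac{\ii qQ}{r}\Big)\phi\Big),\\
\beta_u&=-\frac{r_v}{r}\ee^{-\ii h}\alpha-\frac{\Omega^2}{4}\Big(m^2r+\frac{\ii qQ}{r}\Big)\phi .
\end{aligned}
\end{equation}
Integrating \eqref{ray} from $\Gamma$, we obtain
\begin{equation}\label{R}
r_u=-\tfrac12\Omega^2-R_1,\qquad r_v=\tfrac12\Omega^2-R_2,
\end{equation}
with the oriented integrals
\[
R_1=\int_v^u\frac{\Omega^2(u,v)}{\Omega^2(u',v)}\,\frac{|\alpha|^2}{r}(u',v)\,\dd u',\qquad
R_2=\int_u^v\frac{\Omega^2(u,v)}{\Omega^2(u,v')}\,\frac{|\beta|^2}{r}(u,v')\,\dd v'.
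\]

The \emph{tube data} are the continuous functions $w=(\phi,\alpha,\beta)|_\Gamma$. They satisfy
\begin{equation}\label{comp}
\alpha+\beta=r_0\phi'.
\end{equation}
We define $M(t)$ by $\Omega^2=F(r_0;M(t),Q(t))$ on $\Gamma$. We denote by $(M_*,Q_*)$ the value, or the limit, of $(M,Q)$ at a chosen $t_*\in\bar I\subset[-\infty,+\infty]$.

\begin{lemma}\label{local}
The data $w$ and $(M_*,Q_*)$ are free, subject to \eqref{comp}. They determine $\Omega^2$ and $Q$ on $\Gamma$ by
\begin{equation}\label{tube}
(\Omega^2)'=\frac2{r_0}\big(|\alpha|^2-|\beta|^2\big),\qquad Q'=qr_0\Im\big(\bar\phi(\beta-\alpha)\big).
\end{equation}
If $\Omega^2>0$ on $\Gamma$, they determine a unique solution near $\Gamma$. Over a compact subinterval, this solution can be continued to larger $y$ as long as $r,r^{-1},\sigma,Q,\phi,h$ and their first derivatives stay bounded. Its value at $(u,v)$ depends only on $w,M,Q$ at times between $u$ and $v$.
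\end{lemma}

\begin{proof}
On $\Gamma$, \eqref{er} gives $r_{uv}=\Omega^2(\Omega^2-G)/4r_0$. Differentiate $r_v=-r_u=\Omega^2/2$ along $\Gamma$. We find that \eqref{ray} holds on $\Gamma$ if and only if
\begin{equation}\label{sig}
\Omega^2\sigma_u=2r_{uv}-\frac{2|\beta|^2}{r_0},\qquad\Omega^2\sigma_v=-2r_{uv}+\frac{2|\alpha|^2}{r_0}.
\end{equation}
The sum of these two equations is the first equation in \eqref{tube}, and the second one comes from \eqref{eq}.

We now have Cauchy data on a non-characteristic line for the semilinear system formed by \eqref{er}--\eqref{kg}, \eqref{eh} and the equation for $Q_v$. Picard iteration along characteristics gives existence, uniqueness and the continuation criterion. By \eqref{kg}, the right-hand sides of \eqref{eq} form a closed one-form, so the equation for $Q_u$ holds too. Finally, substituting \eqref{er}--\eqref{eq} gives
\[
\partial_v\big(r(r_{uu}-\sigma_ur_u)+r^2|D_u\phi|^2\big)=0,
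\]
and likewise with $u$ and $v$ exchanged. Hence \eqref{ray} propagates from $\Gamma$.
\end{proof}

The system is invariant under \emph{time reflection}: pull back by $(u,v)\mapsto(-v,-u)$, conjugate $\phi$ and change the sign of $A$. We write $(\phi^\circ,\alpha^\circ,\beta^\circ)[w]$ for the solution with tube data $w$ of the \emph{linear} system, that is \eqref{sys} with the coefficients of the background.

\subsection{Weighted spaces}\label{s23}

For a weight $\rho>0$ on $I$, set $\|f\|_\rho=\sup|f|/\rho$ and $\|f\|_{1,\rho}=\|f\|_\rho+\|f'\|_\rho$. Let $Y_\rho$ be the space of continuous pairs $f=(f_1,f_2)$ with $\|f\|_\rho<\infty$. Let $Y^1_\rho$ be the subspace of Lipschitz pairs with $\|f\|_{1,\rho}<\infty$. The corresponding spaces of tube data satisfying \eqref{comp} are denoted by $W_\rho$ and $W^1_\rho$.

A pair of weights $(\rho,\hat\rho)$ is \emph{admissible} if, for some constants $C_0$ and $n$,
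\[
\rho\le\hat\rho,\qquad\jp t\rho+\hat\rho\le C_0\mu,\qquad\frac{\rho(t)}{\rho(t')}+\frac{\hat\rho(t)}{\hat\rho(t')}\le C_0\jp{t-t'}^n .
\]
In this case $(\rho,\rho)$ is also admissible. The \emph{standard weights} are
\begin{equation}\label{std}
\rho(t)=L^{p-3}(L+|t|)^{-p},\qquad\hat\rho(t)=\jp t\rho(t),\qquad p\ge3,\quad L\ge1 .
\end{equation}
They are admissible uniformly in $L$. Values $L>1$ are needed only for large data.

\section{Global geometry of the solutions}\label{s3}

We solve the sideways problem in Subsection \ref{s31}. The horizons are attached in Subsection \ref{s32}, and the scattering data are defined in Subsection \ref{s33}.

\subsection{Propagation from the tube}\label{s31}

We measure the distance between the geometries of two solutions by
\[
\mathfrak n:=|\dot r|+|\dot Q|+|\nabla\dot\sigma|+|\nabla\dot h|+\jp y^{-1}|\dot\sigma|,
\]
and we write $\mathfrak n^\circ$ when the second solution is the background. We say that a solution satisfies (B$_\delta$) if
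\[
\mathfrak n^\circ\le\delta,\qquad|\alpha|\le\delta\rho(u),\qquad|\beta|\le\delta\rho(v),\qquad\text{and }|\phi|\le\delta\rho\text{ on }\Gamma .
\]

\begin{proposition}\label{side}
Let $(\rho,\hat\rho)$ be admissible on $I$. If
\[
\|w\|_\rho+|M_*-M^\circ|+|Q_*-Q^\circ|\le\varepsilon
\]
with $\varepsilon$ small, then the solution exists on $I\times I$ and satisfies \textup{(B$_{C\varepsilon}$)}. For two such solutions put $d=\|\dot w\|_{\hat\rho}$ and $\eta=|\dot M_*|+|\dot Q_*|$. Then
\begin{gather}
\mathfrak n\lesssim\eta+\varepsilon d,\label{met}\\
\frac{|\dot\alpha-\alpha^\circ[\dot w]|}{\hat\rho(u)}+\frac{|\dot\beta-\beta^\circ[\dot w]|}{\hat\rho(v)}\lesssim\varepsilon(d+\eta).\label{lin}
\end{gather}
The constants depend on the weights only through $C_0$ and $n$. They do not depend on $I$ or $t_*$.
\end{proposition}

\begin{proof}
The two sides of $\Gamma$ are treated separately and in the same way. We work in a region $\{(u,v)\in J^2:y\le\ell\}$, where $J\subset I$ is compact. The factor $\E$ absorbs powers of $\jp y$, so that for instance $\E\hat\rho(v)\lesssim\E\hat\rho(u)$. We will also use $\jp y\le\jp u\jp v$.

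\emph{Step 1: consequences of \textup{(B$_\delta$)}.} Let $\delta$ be small. Then $r\simeq1$ and $\Omega^2\lesssim\E$. The quotient of lapses in $R_1$ differs from its background value by a factor at most $\ee^{\delta|u-u'|}$. Since $(u',v)$ lies between $\Gamma$ and $(u,v)$, this quotient is $\lesssim\ee^{-c|u-u'|}$. The same holds for $R_2$. Therefore \eqref{R} and the first equation of \eqref{sys} give
\begin{equation}\label{step1}
|r_u|\lesssim\E+\delta^2\rho(u)^2,\qquad|r_v|\lesssim\E+\delta^2\rho(v)^2,\qquad|\phi|\lesssim\delta\min\big(1,\jp y^{n+1}\rho(v)\big).
\end{equation}

\emph{Step 2: differences.} Consider two solutions satisfying (B$_\delta$). Let $N(y)$ and $S(y)$ be the suprema of $\mathfrak n$ and of $|\dot\alpha|/\hat\rho(u)+|\dot\beta|/\hat\rho(v)$ over the points with $|u-v|\le y$. Put $B=d+S+\delta N$. These functions are finite and nondecreasing.

The difference of the two values of $\Omega^2$ is $O(\E N)$, and that of $\ee^{\pm\ii h}$ is $O(yN)$. The difference of the quotients in $R_1$ is $O(\ee^{-c|u-u'|}N)$. Hence
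\begin{align*}
|\dot r_u|&\lesssim\E N+\delta B\rho(u)\hat\rho(u),\qquad |\dot r_v|\lesssim\E N+\delta B\rho(v)\hat\rho(v),\\
|\dot\phi|&\lesssim d\hat\rho(v)+\Big|\int_v^u\big(S\hat\rho(u')+\delta N\jp{u'-v}\rho(u')\big)\dd u'\Big|\lesssim B\min\big(\jp v,\jp y^{n+2}\hat\rho(v)\big).
\end{align*}
Insert these bounds and \eqref{step1} in the equation $Q_v=qr\Im(\bar\phi\beta)$, in \eqref{eh}, in \eqref{es} and in \eqref{sys}. We get
\begin{equation}\label{diff}
\begin{aligned}
|\dot Q_v|&\lesssim\delta B\mu(v),\qquad\qquad|\dot h_{uv}|\lesssim\E N,\\
|\dot\sigma_{uv}|&\lesssim\E N+\delta B\big(\E+\mu(u)\mu(v)\big),\\
|\dot\alpha_v|&\lesssim B\hat\rho(u)\big(\E+\delta^2\mu(v)\big),\qquad|\dot\beta_u|\lesssim B\hat\rho(v)\big(\E+\delta^2\mu(u)\big).
\end{aligned}
\end{equation}
The only delicate terms are those in which the linear growth of $\dot h$ is not compensated by $\E$. In $\dot\sigma_{uv}$ such a term is
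\[
\lesssim yN\delta^2\rho(u)\rho(v)\lesssim\delta^2N\mu(u)\mu(v).
\]
In $\dot\alpha_v$ it is
\[
\lesssim yN\delta^3\rho(u)^2\rho(v)\lesssim\delta^3N\hat\rho(u)\mu(v),
\]
and symmetrically in $\dot\beta_u$.

On $\Gamma$ we have $\mathfrak n\lesssim\eta+\delta d$ by \eqref{tube} and \eqref{sig}. We integrate the bound on $\dot r_u$ and the bounds \eqref{diff} along null segments issued from $\Gamma$. Since $\mu$ is bounded and integrable, we obtain
\begin{equation}\label{gron}
\begin{aligned}
N(y)&\lesssim\eta+\delta B(y)+\int_0^y\ee^{-cy'}N(y')\,\dd y',\\
B(y)&\lesssim d+\delta N(y)+\delta^2B(y)+\int_0^y\ee^{-cy'}B(y')\,\dd y'.
\end{aligned}
\end{equation}
Gronwall's lemma applied to the first line gives $N\lesssim\eta+\delta B$. For small $\delta$ the second line then gives $B\lesssim d+\delta\eta$. Thus $N\lesssim\eta+\delta d$. The constants are independent of $\delta$, $J$ and $\ell$.

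\emph{Step 3: existence.} Fix $\delta$ small. Apply Step 2, with $\hat\rho=\rho$, to the solution and the background. It shows that (B$_\delta$) implies (B$_{C\varepsilon}$). If $C\varepsilon<\delta/2$, continuity in $\ell$ and Lemma \ref{local} give the solution on $J^2$, hence on $I^2$. We may now take $\delta=C\varepsilon$ in Step 2, which proves \eqref{met}.

\emph{Step 4: comparison with the linear system.} The coefficients of the last two equations of \eqref{sys} differ from those of the background by $O(\varepsilon\E+\varepsilon^2\rho(u)^2)$ and $O(\varepsilon\E+\varepsilon^2\rho(v)^2)$ respectively. For the coefficients of $\phi$ the difference is $O(\varepsilon\E)$. The terms of Step 2 which contain a difference of two coefficients all carry a factor $\delta$. Consequently $(\dot\phi,\dot\alpha,\dot\beta)$ solves the linear system with errors bounded by $C\varepsilon(d+\eta)$ times
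\[
\jp y\hat\rho(u),\qquad\hat\rho(u)(\E+\mu(v)),\qquad\hat\rho(v)(\E+\mu(u))
\]
in the three equations. In the linear system, all coefficients of the last two equations are $O(\E)$. Let $S^\circ(y)$ be the supremum of the left-hand side of \eqref{lin} over $|u-v|\le y$. Integrating from $\Gamma$ as before,
\[
S^\circ(y)\lesssim\varepsilon(d+\eta)+\int_0^y\ee^{-cy'}S^\circ(y')\,\dd y',
\]
and \eqref{lin} follows.
\end{proof}

\subsection{The horizons}\label{s32}

Take $I=\R$. By \eqref{step1} and the equations, the solutions of Proposition \ref{side} satisfy
\begin{equation}\label{integ}
|\alpha_v|\lesssim\varepsilon\rho(u)\big(\E+\rho(u)\mu(v)\big),\qquad|\sigma_{uv}|+|h_{uv}|\lesssim\E+\mu(u)\mu(v),
\end{equation}
together with the symmetric bound on $\beta_u$. Also $|r_u|+|Q_u|+|\phi_u|\lesssim\E+\mu(u)$. So $r,Q,\phi,\beta,\sigma_v,h_v$ converge as $u\to\pm\infty$, locally uniformly in $v$. Likewise $r,Q,\ee^{\ii h}\phi,\alpha,\sigma_u,h_u$ converge as $v\to\pm\infty$. We call
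\[
\HH^+=\{u=+\infty\},\quad\HH^-=\{v=-\infty\},\quad\II^+=\{v=+\infty\},\quad\II^-=\{u=-\infty\}
\]
the event and cosmological horizons.

Fix $v_0$ and let $\dd U=\Omega^2(u,v_0)\dd u$. Then $\HH^+$ lies at a finite value of $U$, and
\begin{equation}\label{ext}
g=-\exp\Big(\int_{v_0}^v\sigma_v\Big)\dd U\,\dd v+r^2g_{\mathbb S^2}.
\end{equation}
Thus the metric and the fields extend continuously to $\HH^+$. The same holds for the other horizons.

The \emph{trace operators} are
\[
\T^+(w)=\big(\beta(+\infty,\cdot),\alpha(\cdot,+\infty)\big),\qquad\T^-(w)=\big(\alpha(\cdot,-\infty),\beta(-\infty,\cdot)\big).
\]
We write $\T^\pm_\circ$ for the traces of the linear system.

\subsection{The scattering data}\label{s33}

We now use the standard weights \eqref{std}. We take $t_*=+\infty$, and we choose as background the black hole with the final parameters $(M_+,Q_+)=(M_*,Q_*)$. The trace $\T^+(w)$ is expressed in the time of the tube. We convert it into a quantity defined by the geometry of the horizons. Put
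\[
k_1=\sigma_v(+\infty,\cdot),\quad a_1=h_v(+\infty,\cdot),\qquad k_2=\sigma_u(\cdot,+\infty),\quad a_2=-h_u(\cdot,+\infty).
\]
On the background, $k_j=\kappa_j$ and $a_j=\omega_j$. Along the $j$-th horizon the connection is $\partial_t+\ii a_j$, and affine parameters solve $V''=k_jV'$. We choose the increasing one with $V(-\infty)=0$, that is, we measure it from the bifurcation sphere. Define
\[
\tau_j=\kappa_j^{-1}\log V,\qquad\theta_j'=a_j-\omega_j\tau_j' .
\]
The scale of $V$ and the constant in $\theta_j$ are fixed by requiring $\tau_j(t)-t\to0$ and $\theta_j(t)\to0$ as $t\to+\infty$. This plays the role of the choice of origin for the Regge-Wheeler coordinate in the linear theory. The \emph{future scattering data} $f=(f_1,f_2)$ are defined by
\begin{equation}\label{data}
\T^+(w)=\mathcal R_f(w),\qquad\mathcal R_f(w)_j:=\tau_j'\,\ee^{-\ii\theta_j}f_j\circ\tau_j .
\end{equation}
In other words $f_j=rD_\tau\phi$ on the horizon, in the frame where $D_\tau=\partial_\tau+\ii\omega_j$. Past data are defined by time reflection.

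\begin{lemma}\label{drift}
Consider two solutions with the same final parameters and with $\|w\|_\rho\le\varepsilon$. Put $d=\|\dot w\|_{\hat\rho}$. Then
\begin{equation}\label{tau}
|\tau_j'-1|+|\tau_j''|+|\theta_j'|\lesssim\varepsilon^2\jp{t_+}^{-3/2},\qquad|\dot\tau_j'|+|\dot\theta_j'|\lesssim\varepsilon d\jp{t_+}^{-3/2}.
\end{equation}
Moreover, for $u,v\ge T\ge0$,
\begin{equation}\label{late}
\frac{|\alpha-\alpha^\circ[w]|}{\rho(u)}+\frac{|\beta-\beta^\circ[w]|}{\rho(v)}\lesssim\jp T^{-3/4}.
\end{equation}
\end{lemma}

\begin{proof}
The solution on $[T,\infty[^2$ depends only on $w|_{[T,\infty[}$ and on $(M_+,Q_+)$. The weights $\jp T^{3/4}\rho(T+\cdot)$ and $\jp T^{3/4}\hat\rho(T+\cdot)$ are admissible on $[0,\infty[$, uniformly in $T$, because $p\ge3$. In these weights, $\varepsilon$ and $d$ are both multiplied by $\jp T^{-3/4}$. Proposition \ref{side} with $\eta=0$ therefore gives \eqref{late}. It also gives
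\[
|\dot k_j|+|\dot a_j|\lesssim\varepsilon d\jp{t_+}^{-3/2},
\]
where for $t\le0$ we apply the proposition on $\R$. Comparing with the background, we get
\[
|k_j-\kappa_j|+|a_j-\omega_j|\lesssim\varepsilon^2\jp{t_+}^{-3/2}.
\]
Now $\tau_j'=(\kappa_j\zeta)^{-1}$, where
\[
\zeta(t)=\frac{V}{V'}=\int_{-\infty}^t\exp\Big(-\int_{t'}^tk_j\Big)\dd t',\qquad\zeta'=1-k_j\zeta .
\]
Since $k_j\ge\kappa_j/2$, the bounds \eqref{tau} follow.
\end{proof}

In particular the normalization of $\tau_j$ and $\theta_j$ makes sense, and
\begin{equation}\label{tau2}
|\tau_j-t|\lesssim\varepsilon^2\jp t,\qquad|\dot\tau_j|+|\dot\theta_j|\lesssim\varepsilon d\jp t .
\end{equation}
The factor $\jp t$ is the drift caused by the change of mass and charge.

\section{Analytic scattering theory}\label{s4}

In Subsection \ref{s41} we invert the linear trace operators. The scattering results are stated in Subsection \ref{s42} and proved in Subsection \ref{s43}. The weights are the standard ones throughout.

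\subsection{The linear trace operators}\label{s41}

We use the theorems of Wiener and Paley-Wiener in the following form \cite[Chapters 2 and 4]{GLS90}. Let $K$ be a matrix-valued function with $\ee^{\gamma|t|}K\in L^1(\R)$, where $\gamma\ge0$, and let $\hat K(\omega)=\int\ee^{\ii\omega t}K\,\dd t$.
\begin{itemize}
\item If $\det(1+\hat K)\ne0$ on $\{|\Im\omega|\le\gamma\}$, then $(1+K*)^{-1}=1+K^\sharp*$ with $\ee^{\gamma|t|}K^\sharp\in L^1$.
\item Suppose in addition that $K$ is supported in $\{\pm t\ge0\}$ and that the determinant does not vanish on $\{\pm\Im\omega\ge0\}$. Then $K^\sharp$ is supported in the same half-line.
\end{itemize}

For $I=[0,\infty[$ we also need the traces on the two null rays issued from the origin,
\[
\T^0(w)=\big(\phi(0,0),\alpha(\cdot,0),\beta(0,\cdot)\big),
\]
and their linear version $\T^0_\circ$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item Under \textup{(H)}, the operators $\T^\pm_\circ$ are isomorphisms $W_\rho\to Y_\rho$, $W_{\hat\rho}\to Y_{\hat\rho}$ and $W_\rho^1\to Y^1_\rho$. These operators and their inverses preserve the property of being $o(\rho)$ at $+\infty$.
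\item Under \textup{(H$^+$)} and for $L=1$, $\T^0_\circ$ is an isomorphism $W_\rho\to\mathbb C\times Y_\rho$ on $[0,\infty[$.
\item Both hypotheses are open conditions on $(M^\circ,Q^\circ,q)$, and the bounds on the inverses are locally uniform. They hold if $m>0$ and $|q|$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By time reflection it suffices to consider $\T_\circ^-$. Put $z=(\alpha+\frac12r_0\phi,\beta+\frac12r_0\phi)$ on $\Gamma$. By \eqref{comp},
\[
r_0\phi(t)=\int_{-\infty}^t\ee^{t'-t}(z_1+z_2)(t')\,\dd t',
\]
so $w\mapsto z$ is an isomorphism onto $Y_\rho$.

Integrate the linear system from $\Gamma$ and iterate. The coefficients depend only on $u-v$, and the past traces at time $t$ involve only data at times $t'\le t$. Hence
\[
\T^-_\circ w=z+K*z,\qquad\operatorname{supp}K\subset[0,\infty[.
\]
To bound $K$, replace all coefficients by their moduli and take data $\ee^{-\gamma t}$ with $\gamma>0$ small. The coefficients of the last two equations are $O(\E)$. So Gronwall's lemma bounds the resulting series, and $\ee^{\gamma t}K\in L^1$.

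Let $\Im\omega\ge0$. Then $\det(1+\hat K(\omega))=0$ if and only if some nonzero solution with time dependence $\ee^{-\ii\omega t}$ has vanishing past traces. In the static gauge, such a solution is $\ee^{-\ii\omega t}\varphi(x)$ with $t=(u+v)/2$ and $\varphi$ solving \eqref{ode}. As $r\to r_j$, $\varphi$ is a combination of two solutions which behave like $\ee^{\pm\ii(\omega-\omega_j)|x|}$, or like $1$ and $x$ if $\omega=\omega_j$. The past trace is a nonzero multiple of the coefficient of the second one. So the zeros of the determinant are exactly the resonances.

The determinant tends to $1$ as $|\omega|\to\infty$ in $\{\Im\omega\ge-\gamma\}$. Under (H) it thus has no zero in a strip around $\R$. After decreasing $\gamma$, Wiener's theorem applies. Convolutions with exponentially decaying kernels have all the stated properties.

2. Under (H$^+$), the kernel $K^\sharp$ is supported in $[0,\infty[$. Given $(c_0,f)\in\mathbb C\times Y_\rho$, the linear characteristic problem with these data has a unique solution on $[0,\infty[^2$. Let $w$ be its trace on $\Gamma$. Extend $w$ to $\R$, respecting \eqref{comp}, so that it vanishes for $t\le-1$ and is $O(|c_0|+|f(0)|)$ on $[-1,0]$. Then solve from $\Gamma$ on all of $\R^2$.

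Consider the region $v\le\min(u,0)$. There we integrate the equations for $\phi$ and $\beta$ from $\Gamma$. We integrate the equation for $\alpha$ from $\Gamma$ if $u\le0$, and from the ray $\{v=0\}$ if $u\ge0$. Gronwall's lemma in $y$ gives $|\alpha|\lesssim(|c_0|+\|f\|_\rho)\rho(u)$. The other side is similar, and therefore
\[
\|z+K*z\|_\rho\lesssim|c_0|+\|f\|_\rho .
\]
Since $z$ vanishes in the past, we may apply $1+K^\sharp*$. This yields $\|w\|_\rho\lesssim|c_0|+\|f\|_\rho$. Boundedness of $\T^0_\circ$ is again a consequence of Gronwall's lemma.

3. The kernel $K$ depends continuously on the parameters in the weighted $L^1$ space, which gives openness and uniformity. Now let $q=0$ and $m>0$. Multiply \eqref{ode} by $r^2\bar\varphi$ and integrate. If $\Im\omega>0$ or $\omega=0$, the boundary terms vanish and positivity forces $\varphi=0$. If $\omega\in\R\setminus\{0\}$, the imaginary part shows that $\varphi$ tends to zero at both ends, so again $\varphi=0$.
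\end{proof}

The last assertion is the spherically symmetric case of a result of \cite{Be18}.

\subsection{Analytic scattering results}\label{s42}

In the following statements, $p\ge3$ is fixed and $\mathcal U$ is a small neighbourhood of $(M^\circ,Q^\circ)$. The constants $\varepsilon_0,C>0$ do not depend on $L$.

\begin{theorem}[Wave operators]\label{wave}
Assume \textup{(H)} and let $(M_+,Q_+)\in\mathcal U$.
\begin{enumerate}
\item Let $\|f\|_{1,\rho}\le\varepsilon_0/C$. Among the exterior solutions on $\R^2$ with $\|w\|_\rho\le\varepsilon_0$ and with final parameters $(M_+,Q_+)$, exactly one has future scattering data $f$. It satisfies $\|w\|_{1,\rho}\le C\|f\|_{1,\rho}$. Two such solutions satisfy $\|\dot w\|_{\hat\rho}\le C\|\dot f\|_{\hat\rho}$.
\item Every exterior solution on $\R^2$ with these final parameters and with $\|w\|_{1,\rho}\le\varepsilon_0$ has future scattering data, and $\|f\|_{1,\rho}\le C\|w\|_{1,\rho}$.
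\end{enumerate}
The same statements hold for the past.
\end{theorem}

\begin{theorem}[Scattering operator]\label{smatrix}
Assume \textup{(H)} and take $L=1$. The map
\[
\mathbb S:(M_-,Q_-,f^-)\longmapsto(M_+,Q_+,f^+)
\]
is defined and injective on a neighbourhood of $(M^\circ,Q^\circ,0)$ in $\R^2\times Y^1_\rho$. Its image contains a neighbourhood of the same point. We have
\[
\|f^+\|_{1,\rho}\simeq\|f^-\|_{1,\rho},\qquad|M_+-M_-|+|Q_+-Q_-|\lesssim\|f^-\|_{1,\rho}^2 .
\]
The maps $\mathbb S$ and $\mathbb S^{-1}$ are continuous for the topology of locally uniform convergence.
\end{theorem}

We next describe regular initial data. Take a sphere of radius $r_0$ with parameters $(M_0,Q_0)\in\mathcal U$, and let $F_0=F(r_0;M_0,Q_0)$. Consider the ingoing and outgoing null segments issued from it. Give them affine parameters $U\in[0,U_1]$ and $V\in[0,V_1]$, normalized by $-\partial_Ur=\partial_Vr=F_0/2$ on the sphere. Fix $U_1$ and $V_1$ slightly larger than $2(r_0-r_1)/F_0$ and $2(r_2-r_0)/F_0$, so that the segments cross the horizons of the background. The free data are the values $\phi_1(U)$ and $\phi_2(V)$ of the field in parallel frames, with $\phi_1(0)=\phi_2(0)$.

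\begin{theorem}[Asymptotic completeness for regular data]\label{cauchy}
Assume \textup{(H$^+$)} and take $L=1$. Suppose that $\varepsilon:=\|\phi_1\|_{C^2}+\|\phi_2\|_{C^2}$ is small. Then there are $U_\infty<U_1$, $V_\infty<V_1$ and an exterior solution on $\R^2$ with $\|w\|_{1,\rho}\lesssim\varepsilon$, whose region $\{u,v\ge0\}$ is the development of the data on $\{U<U_\infty\}\cup\{V<V_\infty\}$.
\end{theorem}

The tube is future complete, and $\{u,v\ge0\}$ is the part of the development from which it can be reached. So $U=U_\infty$ and $V=V_\infty$ are the event and cosmological horizons of the perturbed black hole. By Theorem \ref{wave}, the solution lies in the range of the wave operator.

\subsection{Proof of the analytic results}\label{s43}

\begin{proof}[Proof of Theorem \ref{wave}]
We take $(M_+,Q_+)$ as background, which is allowed by part 3 of Lemma \ref{linear}. Put $\mathcal N=\T^+-\T^+_\circ$. If $\|w\|_\rho,\|\tilde w\|_\rho\le\varepsilon$, then \eqref{lin} gives
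\begin{equation}\label{N1}
\|\mathcal N(w)-\mathcal N(\tilde w)\|_{\hat\rho}\lesssim\varepsilon\|w-\tilde w\|_{\hat\rho},
\end{equation}
and the same estimate holds with $\rho$ in place of $\hat\rho$. The map $\mathcal N$ commutes with translations. Taking $\tilde w=0$, then $\tilde w=w(\cdot+s)$ with $s\to0$, we obtain
\begin{equation}\label{N2}
\|\mathcal N(w)\|_{1,\rho}\lesssim\varepsilon\|w\|_{1,\rho}.
\end{equation}
By \eqref{tau2}, $\rho(t')\simeq\rho(t)$ for all $t'$ between $\tau_j(t)$ and $\tilde\tau_j(t)$. Hence \eqref{tau} and \eqref{tau2} give
\begin{equation}\label{R2}
\begin{gathered}
\|\mathcal R_f(w)\|_{1,\rho}\lesssim\|f\|_{1,\rho},\\
\|\mathcal R_f(w)-\mathcal R_{\tilde f}(\tilde w)\|_{\hat\rho}\lesssim\|f-\tilde f\|_{\hat\rho}+\varepsilon\|f\|_{1,\rho}\|w-\tilde w\|_{\hat\rho}.
\end{gathered}
\end{equation}
The drift costs one derivative and one power of $\jp t$. Both losses fall on the given function $f$, and not on the unknown.

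Equation \eqref{data} is equivalent to
\begin{equation}\label{fix}
w=(\T^+_\circ)^{-1}\big(\mathcal R_f(w)-\mathcal N(w)\big).
\end{equation}
The ball $\{\|w\|_{1,\rho}\le C\|f\|_{1,\rho}\}$ is complete for the norm $\|\cdot\|_{\hat\rho}$. For $C$ large and $\varepsilon_0$ small, the right-hand side of \eqref{fix} preserves this ball, by \eqref{N2} and \eqref{R2}. It is a contraction for $\|\cdot\|_{\hat\rho}$, by \eqref{N1} and \eqref{R2}. This proves existence. The contraction estimate only uses $\|w\|_\rho\le\varepsilon_0$, so it also gives uniqueness and the Lipschitz bound.

For part 2, \eqref{N2} gives $\|\T^+(w)\|_{1,\rho}\lesssim\|w\|_{1,\rho}$. By \eqref{data},
\[
f_j=\big(\ee^{\ii\theta_j}\T^+(w)_j/\tau_j'\big)\circ\tau_j^{-1},
\]
and we conclude with \eqref{tau}. The statements for the past follow by time reflection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smatrix}]
Apply part 1 of Theorem \ref{wave} in the past, then part 2 in the future. The bound on the parameters comes from \eqref{tube}. Injectivity follows from the uniqueness in part 1. Exchanging future and past gives the statement on the image and the equivalence of the norms.

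Consider the set of triples $(M_-,Q_-,w)$ with parameters in a small compact neighbourhood and with $\|w\|_{1,\rho}\le\varepsilon$. It is compact for the norm $\|\cdot\|_{\hat\rho}$, by Ascoli's theorem. Along a convergent sequence, the traces and the functions $k_j,a_j$ converge uniformly by Proposition \ref{side}. By \eqref{tau} and dominated convergence, $\tau_j$ and $\theta_j$ converge locally uniformly. So the maps to past and to future data are continuous on this compact set. They are injective if $\varepsilon$ is small, hence homeomorphisms onto their images.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cauchy}]
Take $I=[0,\infty[$, $t_*=0$ and the background $(M_0,Q_0)$. For $\|w\|_\rho\lesssim\varepsilon$, the affine parameters on the two initial rays are
\[
U(u)=F_0^{-1}\int_0^u\Omega^2(u',0)\,\dd u',\qquad V(v)=F_0^{-1}\int_0^v\Omega^2(0,v')\,\dd v' .
\]
By \eqref{met} they differ by $O(\varepsilon^2)$ from their background values. So their limits $U_\infty,V_\infty$ are smaller than $U_1,V_1$. The solution takes the given data if and only if
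\begin{equation}\label{char}
\T^0(w)=\Big(\phi_1(0),\ \big(r\ee^{\ii h}\big)(\cdot,0)\,U'\phi_1'(U),\ \big(r\ee^{-\ii h}\big)(0,\cdot)\,V'\phi_2'(V)\Big).
\end{equation}
The functions $U'$ and $V'$ decay exponentially. Hence the right-hand side is $O(\varepsilon)$ in $\mathbb C\times Y_\rho$. By \eqref{met}, it is Lipschitz in $w\in W_\rho$ with constant $O(\varepsilon)$. By \eqref{lin}, $\T^0-\T^0_\circ$ also has Lipschitz constant $O(\varepsilon)$. Part 2 of Lemma \ref{linear} and the contraction principle give a solution of \eqref{char} with $\|w\|_\rho\lesssim\varepsilon$. By uniqueness for the characteristic problem, it is the development of the data.

To estimate $w'$, compare this solution with its translate by $s\in\,]0,1]$. By \eqref{tube}, the parameters at $t=0$ of the two solutions differ by $\eta\lesssim\varepsilon^2s$. The bound \eqref{integ} gives $|\alpha_v|\lesssim\varepsilon\rho(u)$. Differentiating \eqref{char} gives $|\alpha_u(u,0)|\lesssim\varepsilon\rho(u)$. Therefore
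\[
|\alpha(u+s,s)-\alpha(u,0)|\lesssim\varepsilon s\rho(u),
\]
and similarly for the other components of $\T^0$. Now \eqref{lin} and Lemma \ref{linear} yield $\|w(\cdot+s)-w\|_\rho\lesssim\varepsilon s$. Thus $\|w\|_{1,\rho}\lesssim\varepsilon$. Finally, extend $w$ to an element of $W^1_\rho$ on $\R$ with comparable norm, and apply Proposition \ref{side}.
\end{proof}

\section{Geometric consequences}\label{s5}

We state the result on large data and singular horizons in Subsection \ref{s51}. Subsection \ref{s52} adapts the construction to $\Lambda=0$, and Subsection \ref{s53} contains the proof. We consider two cases:
\begin{center}
(a) $\Lambda>0$ and (H) holds;\qquad(b) $\Lambda=q=m=0$ and $|Q^\circ|<M^\circ$.
\end{center}
In case (b), $r_1$ is the largest zero of $F$ and $r_0>r_1$. Then $\II^+=\{v=+\infty\}$ is null infinity, $\tau_2$ is the Bondi time, and $f_2=\partial_\tau(r\phi)$ is the derivative of the radiation field.

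\subsection{Singular horizons}\label{s51}

Let $p>3$, and let $\mathcal Y$ be the Banach space $Y^1_\rho$ on $[0,\infty[$ with $\rho=\jp t^{-p}$.

\begin{theorem}[Large data and singular horizons]\label{sing}
Assume \textup{(a)} or \textup{(b)}. There is a proper closed subspace $Z_1\subset\mathcal Y$ with the following property. For every $f\in\mathcal Y$, there are $T$ and an exterior solution on $[T,\infty[^2$ such that:
\begin{enumerate}
\item Its final parameters are $(M^\circ,Q^\circ)$. For a suitable origin of the affine parameters, its scattering data coincide with $f$ for large $\tau$. The metric and the fields extend continuously to $\HH^+$.
\item If $f\notin Z_1$, then along every ingoing ray $\{v=v_0\}$, with affine parameter $U$, we have
\[
\int\mathrm{Ric}(\partial_U,\partial_U)\,\dd U=\int|\partial_Ur|^2\,\dd U=+\infty,\qquad\partial_Ur\to-\infty .
\]
If in addition $f_1$ is not compactly supported, then $g^{-1}(\dd r,\dd r)\to+\infty$ along these rays, so that the Hawking mass blows up.
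\item In case \textup{(a)}, the analogous statements hold at $\II^+$, with a proper closed subspace $Z_2$. Moreover $Z_1\cap Z_2=\{f:f=o(\tau^{-p})\}$.
\end{enumerate}
\end{theorem}

The complement of $Z_1$ is open and dense. The function $\partial_Ur/r$ is a Christoffel symbol of \eqref{ext}, so part 2 is the behaviour predicted in \cite{DHR}. By part 3, if $\Lambda>0$ then \emph{every} tail which is not $o(\tau^{-p})$ makes at least one horizon singular. The proof of parts 2 and 3 applies to all the solutions of Theorem \ref{wave}.

\subsection{The asymptotically flat case}\label{s52}

\begin{proposition}\label{flat}
Assume \textup{(b)}, and let $\rho$ be the standard weight. If $f$ is defined on $[-1,\infty[$ and $\|f\|_{1,\rho}$ is small, uniformly in $L$, then there is an exterior solution on $[0,\infty[^2$ with final parameters $(M^\circ,Q^\circ)$ and scattering data $f$. It satisfies $\|w\|_\rho\lesssim\|f\|_{1,\rho}$. On the side $u\ge v$ it satisfies \eqref{integ} and \eqref{late}.
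\end{proposition}

\begin{proof}
We take $I=[0,\infty[$, $t_*=+\infty$ and $\hat\rho=\rho$. On the side $u\ge v$, Proposition \ref{side} applies without change.

\emph{The side $v\ge u$.} Put $\Psi=r\phi$ and $\chi=\Psi_u$. Define the Hawking mass $\varpi$ by $F(r;\varpi,Q)=-4r_ur_v/\Omega^2$. The charge $Q$ is constant. With $F=F(r;\varpi,Q)$, equations \eqref{er}, \eqref{kg} and \eqref{ray} give
\[
r_{uv}=\frac{2r_ur_v}{r^2F}\Big(\varpi-\frac{Q^2}r\Big),\qquad\chi_v=\frac{r_{uv}}r\Psi,\qquad\varpi_u=\frac F{2r_u}\Big|\chi-\frac{r_u}r\Psi\Big|^2 .
\]
We replace $\mathfrak n$ by $|\nabla\dot r|+|\dot\varpi|$, and the pair $(\alpha,\beta)$ by $\chi$. So (B$_\delta$) now reads
\[
|\nabla(r-r^\circ)|+|\varpi-M^\circ|\le\delta,\qquad|\chi|\le\delta\rho(u),
\]
together with the bound on $\phi|_\Gamma$. It implies $r\simeq\jp y$ and $F\simeq r_v\simeq-r_u\simeq1$. Since $\rho$ is nonincreasing, it also implies $|\Psi|\lesssim\delta\jp y\rho(u)$. The remaining quantities in Lemma \ref{local} then solve linear equations, so they stay bounded on compact sets.

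For two solutions, with $N,S,B$ as in Step 2 of Proposition \ref{side}, we find
\begin{gather*}
|\dot r|\le yN,\qquad|\dot\Psi|\lesssim\jp yB\rho(u),\qquad|\dot r_{uv}|\lesssim\jp y^{-2}N,\\
|\dot\varpi_u|\lesssim\delta B\rho(u)^2,\qquad|\dot\chi_v|\lesssim\jp y^{-2}B\rho(u).
\end{gather*}
Hence \eqref{gron} holds with the integrable function $\jp{y'}^{-2}$ in place of $\ee^{-cy'}$. The coefficient $r_{uv}/r$ differs from its background value by $O(\delta\jp y^{-3})$. Steps 3 and 4 therefore give global existence, \eqref{met}, and \eqref{lin} for $\chi$.

\emph{The scattering data.} We now have
\[
\T^+(w)=\big(\beta(+\infty,\cdot),\chi(\cdot,+\infty)\big),\qquad\tau_2'=-2r_u(\cdot,+\infty),\qquad\theta_j=0 .
\]
We define $\tau_1$ as before, after setting $k_1=\kappa_1$ for $t<0$. This fixes the origin of the affine parameter. The proof of Lemma \ref{drift} gives \eqref{late} and its analogue for $\chi$. It also gives the bounds \eqref{tau} on $\tau_j'-1$ and $\dot\tau_j'$. On the half-line these imply $|\tau_j-t|\lesssim\varepsilon^2$ and $|\dot\tau_j|\lesssim\varepsilon d$.

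\emph{The linear operator.} Put $z=(\beta-\frac12r_0\phi,\alpha-\frac12r_0\phi)$. As in Lemma \ref{linear}, $\T^+_\circ w=z+K*z$, where now $K$ is supported in $]-\infty,0]$. The majorant argument with constant data gives $K\in L^1$, because $\int\jp y^{-3}\jp y\,\dd y<\infty$.

Suppose $\det(1+\hat K(\omega))=0$ with $\Im\omega\le0$. Then there is a nonzero solution $\Psi=\ee^{-\ii\omega t}\psi(x)$ with vanishing future traces, where
\[
-\psi''+\frac{FF'}r\psi=\omega^2\psi,\qquad\frac{FF'}r>0 .
\]
If $\omega\ne0$, then $\psi$ is asymptotic to multiples of $\ee^{-\ii\omega|x|}$ at both ends. This is excluded by positivity if $\Im\omega<0$, and by the Wronskian if $\omega$ is real. If $\omega=0$, the vanishing of the trace on $\HH^+$ forces $\phi$ to be constant. Then $\chi(u,+\infty)=-\phi/2\ne0$, a contradiction.

By the Paley-Wiener theorem, $K^\sharp\in L^1$ is supported in $]-\infty,0]$. Since $\rho$ is nonincreasing, $\T^+_\circ$ is an isomorphism $W_\rho\to Y_\rho$ on $[0,\infty[$. This operator and its inverse preserve both $o(\rho)$ and the subspaces with superscript $1$.

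We now solve \eqref{fix} by contraction in $W_\rho$. There is no loss of weight, since $\dot\tau_j$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{sing}}\label{s53}

\emph{Existence.} For the weight \eqref{std}, the translate $f(\cdot+L)$ satisfies $\|f(\cdot+L)\|_{1,\rho}\lesssim L^{3-p}\|f\|_{\mathcal Y}$ on $[-1,\infty[$. This is small for large $L$. In case (a), cut it off for negative times and apply Theorem \ref{wave}. In case (b), apply Proposition \ref{flat}. Translating back gives part 1; the continuous extension was obtained in Subsection \ref{s32}. From now on all asymptotics are taken at $+\infty$.

\emph{The tail at the horizon.} Extend $f$ to $\R$ by a cut-off and let $w^\circ=(\T^+_\circ)^{-1}f$. In case (b), we invert on the half-line and then extend $w^\circ$ by a cut-off. Let
\[
\Theta_1=\alpha^\circ[w^\circ](\cdot,-\infty)
\]
be the trace on $\HH^-$ of the linear solution with future data $f$. It satisfies $|\Theta_1|+|\Theta_1'|\lesssim t^{-p}$. Modulo $o(t^{-p})$ it does not depend on the cut-offs. Define
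\[
Z_1=\{f\in\mathcal Y:\Theta_1=o(t^{-p})\}.
\]
This is a closed subspace. To see that it is proper, take $w^\circ=(0,\alpha,-\alpha)$ with $\alpha=\ee^{-\ii\omega t}\jp t^{-p}$. Then $\Theta_1=\alpha+K_1*\alpha$ with an exponentially decaying kernel $K_1$. So $t^p\ee^{\ii\omega t}\Theta_1\to1+\hat K_1(\omega)$, which is nonzero for large real $\omega$.

We claim that the nonlinear solution satisfies, for each fixed $v$,
\begin{equation}\label{tail}
\alpha(u,v)=\Theta_1(u)+o(u^{-p}).
\end{equation}
Since $\tau_j-t$, $\tau_j'-1$ and $\theta_j$ tend to zero, \eqref{data} gives $\T^+(w)=f+o(t^{-p})$. By \eqref{late}, and its analogue for $\chi$ in case (b), $\T^+(w)=\T^+_\circ w+o(t^{-p})$. Hence $w=w^\circ+o(t^{-p})$, and therefore
\[
\alpha^\circ[w](u,-\infty)=\Theta_1(u)+o(u^{-p}).
\]
By \eqref{late} again,
\[
\alpha(u,u/2)=\alpha^\circ[w](u,u/2)+o(u^{-p}).
\]
Finally, by \eqref{integ}, $\alpha(u,\cdot)$ varies by $O(\ee^{-cu}+u^{-2p})$ between $v$ and $u/2$. In the same way $\alpha^\circ[w](u,\cdot)$ varies by $O(\ee^{-cu})$ between $-\infty$ and $u/2$. This proves \eqref{tail}.

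\emph{Blow-up.} Let $f\notin Z_1$. By \eqref{tail} and the bound on $\Theta_1'$, there are intervals $J_n$ of a fixed length, tending to $+\infty$, on which $|\alpha(u,v_0)|\gtrsim u^{-p}$. We have $\dd U=\Omega^2\dd u$ and $\Omega^2\lesssim\ee^{-cu}$. The Einstein equations give $\mathrm{Ric}(\partial_U,\partial_U)=2|D_U\phi|^2$. Hence
\[
\int\mathrm{Ric}(\partial_U,\partial_U)\,\dd U=2\int\frac{|\alpha|^2}{r^2\Omega^2}\,\dd u=+\infty .
\]
By \eqref{ray}, $\partial_Ur=\Omega^{-2}r_u\to-\infty$.

Since $\sigma_u$ is bounded, \eqref{R} gives $-r_u\ge R_1\gtrsim u^{-2p}$ on the right half of each $J_n$. Thus
\[
\int|\partial_Ur|^2\,\dd U=\int\Omega^{-2}r_u^2\,\dd u=+\infty .
\]
If $f_1$ is not compactly supported, then \eqref{R} and Fatou's lemma give
\[
\liminf_{u\to\infty}r_v(u,v_0)\ge\int_{v_0}^\infty\exp\Big(-\int_{v_0}^{v'}k_1\Big)\frac{|\beta|^2}{r}(+\infty,v')\,\dd v'>0 .
\]
Therefore $g^{-1}(\dd r,\dd r)=-4r_v\,\partial_Ur\to+\infty$. This proves part 2.

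\emph{The cosmological horizon.} In case (a), exchange the roles of $u$ and $v$, and replace $\Theta_1$ by $\Theta_2=\beta^\circ[w^\circ](-\infty,\cdot)$. The only change is that now $-r_v=R_2-\frac12\Omega^2$. The last term is exponentially small and does not affect the lower bound on the intervals $J_n$.

Finally,
\[
(\Theta_1,\Theta_2)=\T^-_\circ(\T^+_\circ)^{-1}f
\]
is the linear scattering operator applied to $f$. By Lemma \ref{linear}, this operator and its inverse preserve $o(t^{-p})$. This gives the description of $Z_1\cap Z_2$.\qed

\end{document}
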